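\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{clm}{Claim}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title{Triangle-free subgraphs with nearly optimal\\ fractional chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mohar and Wu showed that a graph of huge fractional chromatic number has a triangle-free subgraph of large fractional chromatic number. We prove that every graph with fractional chromatic number $k$ has a triangle-free subgraph with fractional chromatic number at least $(1-o(1))\sqrt{k/\ln k}$. This is within a factor $\sqrt2+o(1)$ of optimal, and it matches the best constant known for complete graphs. For $K_s$-free subgraphs we prove the bound $k^{(s-2)/(s-1)}/(\ln k)^8$, whose exponent is optimal for every $s\ge3$.
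\end{abstract}

\section{Outline}

R\"odl \cite{Rodl} proved in 1977 that every graph of sufficiently large chromatic number has a triangle-free subgraph of large chromatic number. Mohar and Wu \cite{MW} obtained the same conclusion for the fractional chromatic number $\chi_f$.

\begin{thm}[Mohar and Wu]
For each $x\ge1$ there is a number $k$ such that any graph with $\chi_f\ge k$ has a triangle-free subgraph with $\chi_f\ge x$.
\end{thm}

Write $k(x)$ for the infimum of these numbers $k$. The argument in \cite{MW} gives a tower-type bound on $k(x)$. The best published bound that we know, due to Steiner \cite{Steiner}, is $k(x)\le\exp(x^{3+o(1)})$. Lower bounds come from complete graphs, through the following result of \cite{MS}.

\begin{thm}[Martinsson and Steiner]\label{thm:MS}
A triangle-free graph of order $n$ has fractional chromatic number at most $(\sqrt2+o(1))\sqrt{n/\ln n}$.
\end{thm}

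Kim \cite{Kim} showed that this is the right order of magnitude. The best construction is due to Hefty, Horn, King and Pfender \cite{HHKP}, who built on \cite{CJMS}. It proves $R(3,t)\ge(\frac12-o(1))t^2/\ln t$, and so gives a triangle-free subgraph of $K_n$ with $\chi_f\ge(1-o(1))\sqrt{n/\ln n}$. Our main result is that the same bound, with the same constant, holds in every graph.

\begin{thm}\label{thm:main}
Every graph $G$ with $\chi_f(G)\ge k$ has a triangle-free subgraph $H$ with
$$\chi_f(H)\ge(1-o(1))\sqrt{\frac{k}{\ln k}}\qquad(k\to\infty).$$
Together with Theorem \ref{thm:MS}, this gives
$$(1-o(1))\,x^2\ln x\le k(x)\le(2+o(1))\,x^2\ln x.$$
\end{thm}

The remaining factor of two is the same as the gap between the bounds of \cite{HHKP} and of Shearer \cite{Shearer} on $R(3,t)$. There the construction is conjectured to be tight (see \cite{HHKP}), and we expect the same here.

\begin{conj}\label{conj}
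$k(x)=(2+o(1))\,x^2\ln x$.
\end{conj}

We do not prove Conjecture \ref{conj}. A proof using complete graphs for the lower bound would determine $R(3,t)$ asymptotically.

Our second result concerns larger cliques. It is proved in Section \ref{sect:cliques}, using Brada\v c's construction \cite{Bradac} for off-diagonal Ramsey numbers.

\begin{thm}\label{thm:cliques}
Let $s\ge3$ and let $k$ be large in terms of $s$. Every graph $G$ with $\chi_f(G)\ge k$ has a $K_s$-free subgraph $H$ with $\chi_f(H)\ge k^{(s-2)/(s-1)}/(\ln k)^8$.
\end{thm}

The Erd\H os--Szekeres bound $R(s,t)=O(t^{s-1})$ implies that a $K_s$-free graph of order $n$ has chromatic number $O(n^{(s-2)/(s-1)})$. So only the logarithmic factor can be improved.

\subsection*{Related problems}

Erd\H os and Hajnal conjectured that R\"odl's theorem extends to subgraphs of any prescribed girth. Li \cite{Li} confirmed this for graphs with polynomially many edges in terms of their chromatic number, and Steiner \cite{Steiner} proved the version for odd girth. The conjecture itself was disproved by Kohlmeyer and Kruer; see Nguyen and Walczak \cite{NW}.

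The following question asks whether complete graphs are the worst case. It might be answered without knowing $R(3,t)$.

\begin{problem}
Let $r(x)$ be the least order of a triangle-free graph with $\chi_f\ge x$. Is $k(x)=(1+o(1))r(x)$?
\end{problem}

\section{Proof of Theorem \ref{thm:main}}

We map $G$ at random into a fixed triangle-free graph and keep the edges that are mapped to edges. The target is a version of the graph of \cite{HHKP}. Since neither the order nor the degrees of $G$ are bounded in terms of $k$, we analyze the map by entropy. The idea of processing vertices by decreasing weight comes from \cite{MW}.

Let $G$ have vertex-set $V$ and $\chi_f(G)=k$, where $k$ is large, and put $\lambda=\ln k$. We write $N(v)$ and $N[v]$ for open and closed neighborhoods in $G$. For $y:V\to\mathbb R$, let $y(S)=\sum_{v\in S}y_v$, and let $\alpha(y)$ be the maximum of $y(S)$ over independent sets $S$ of $G$. By linear programming duality,
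\begin{equation}\label{eq:dual}
y(V)\le k\,\alpha(y)\quad\text{for all }y\ge0,
\end{equation}
and there is $w\ge0$ with $w(V)=k$ and $\alpha(w)=1$. Deleting vertices of weight zero, we assume $w>0$. Greedy coloring gives, for integers $m$:
\begin{equation}\label{eq:greedy}
\text{if $S$ is ordered and each vertex has fewer than $m$ earlier neighbors in $S$, then $w(S)\le m$.}
\end{equation}

All random variables take finitely many values, and $\Ent$ denotes entropy with natural logarithms. We use three standard facts. First, for a distribution $\nu$ on a finite set $\Phi$, let $D(\nu)=\ln|\Phi|-\Ent(\nu)\ge0$. Gibbs' inequality says that for every $\sigma:\Phi\to\mathbb R$,
\begin{equation}\label{eq:gibbs}
D(\nu)\ge\sum_\psi\nu(\psi)\sigma(\psi)-\ln\Bigl(\frac1{|\Phi|}\sum_{\psi:\,\nu(\psi)>0}e^{\sigma(\psi)}\Bigr).
\end{equation}
Second, if $M$ is either blank or takes one of $m$ other values, then (\ref{eq:gibbs}) gives, for every $\beta>0$,
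\begin{equation}\label{eq:ent}
\Ent(M)\le\Pr(M\text{ is not blank})\ln(m/\beta)+\beta.
\end{equation}
Third, let $\xi_i\in[0,1]$ be adapted to a filtration, and let $\mu$ be the sum of their conditional expectations given the past. For $0<\theta\le1$ and $h>0$, the exponential supermartingale shows that each of the inequalities
\begin{equation}\label{eq:conc}
(1-\theta)\mu-h/\theta<\sum_i\xi_i<(1+\theta)\mu+h/\theta
\end{equation}
fails with probability at most $e^{-h}$.

The next lemma takes the place of a union bound.

\begin{lem}\label{lem:info}
Let $\ph:V\to\Phi$ be uniformly random. Let $W$ be a random variable, possibly dependent on $\ph$, that determines a sequence $v_1,\dots,v_m$ of distinct vertices. For $i\le m$, let $\nu_i$ be a distribution on $\Phi$ that is a function of $W$ and $\ph(v_1),\dots,\ph(v_{i-1})$. Then
$$\E\sum_{i\le m}\ln\bigl(|\Phi|\,\nu_i(\ph(v_i))\bigr)\le\Ent(W).$$
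\end{lem}

\begin{proof}
For a value $\omega$ of $W$, let $P(\omega)=\Pr(W=\omega)$, and let $Z_\omega(\ph)=\prod_i|\Phi|\nu_i(\ph(v_i))$, computed with $\omega$ in place of $W$. Averaging over $\ph(v_m),\dots,\ph(v_1)$ in turn gives $\E Z_\omega(\ph)=1$. Thus $\E[P(W)Z_W(\ph)]\le\sum_\omega P(\omega)\E Z_\omega(\ph)=1$. Now apply Jensen's inequality to the logarithm.
\end{proof}

In our applications, $\nu_i$ is the conditional law of $\ph(v_i)$ given some history that determines whether $i\le m$ (for impossible histories we take the uniform law). The left-hand side is then $\E\sum_{i\le m}D(\nu_i)$.

We now build the target graph. Put
$$a=\lceil\sqrt{k\lambda}\,\rceil,\qquad b=\frac a\lambda,\qquad p=\frac\lambda{2a},\qquad n=\lfloor k/\lambda^3\rfloor,\qquad\delta=(\ln\lambda)^{-1/2}.$$
Then $e^{pa}=\sqrt k$, $pb=\frac12$, $2p\le a/k$, $p^2n\le1/(4\lambda^2)$ and $pn\le\sqrt k/\lambda^2$. Also, $k^\delta$ exceeds every fixed power of $\lambda$.

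Call the elements of $[n]$ \emph{labels}. Throughout, $c\in\{1,2\}$ and $\bar c=3-c$. Let $\Gamma_1,\Gamma_2$ be independent copies of $G(n,p)$, and let $\Gamma'_c$ be a maximal triangle-free spanning subgraph of $\Gamma_c$. Write $\Gamma_c(z)$ for the neighborhood of $z$ in $\Gamma_c$. Two labels, possibly equal, are \emph{$c$-close} if they have a common neighbor in $\Gamma_c$.

The graph $F$ has vertex-set $\Phi=[n]^2$. Two pairs $\psi,\psi'$ are joined \emph{in color $c$} if $\psi_c\psi'_c\in E(\Gamma'_c)$ and $\psi_{\bar c},\psi'_{\bar c}$ are not $\bar c$-close. This graph is triangle-free. Indeed, two edges $\psi\psi'$, $\psi\psi''$ of a triangle would share a color $c$. Then $\psi'_c,\psi''_c$ are $c$-close and nonadjacent in $\Gamma'_c$, so the third edge has neither color.

A list of at most $a$ labels is \emph{spread} if no label occurs in it more than $a/\lambda^8$ times.

\begin{lem}\label{lem:F}
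With probability $1-o(1)$, the following hold for $c=1,2$.
\begin{enumerate}
\item[(i)] For distinct labels $z,z'$ we have $1\le|\Gamma_c(z)|\le(1+1/\lambda)pn$ and $|\Gamma_c(z)\cap\Gamma_c(z')|\le\lambda$.
\item[(ii)] For each spread list $T$ there is a set $\Ex_c(T)$ of at most $\lambda^{15}$ labels such that every $r\notin\Ex_c(T)$ has a neighbor $z\in\Gamma_c(r)$ for which $r$ is $c$-close to at most $b$ entries of $T$ outside $\Gamma_c(z)$. Moreover, at most $\sqrt k$ labels are $c$-close to more than $2b$ entries of $T$.
\item[(iii)] Let $T$ be a list of at most $2a$ elements of $\Phi$ whose $c$-coordinates take at least $t$ values, where $t\le a$. There is a set $Q$ of at most $k^{1+\delta}e^{-pt}$ labels with the following property. If $\psi$ is adjacent in $F$ to no entry of $T$, and $\psi_{\bar c}$ is $\bar c$-close to the $\bar c$-coordinates of at most $4b$ entries, then $\psi_c\in Q$.
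\end{enumerate}
\end{lem}

\begin{proof}
Unless stated otherwise, neighbors and closeness refer to $\Gamma_c$. Part (i) follows from (\ref{eq:conc}) and the bound $n^2(p^2n)^\lambda=o(1)$.

(ii) Let $s=\lceil\lambda^3\rceil$ and let $R$ be a set of $s$ labels. Expose the edges meeting $R$, and let $R_1$ be the set of labels outside $R$ with a neighbor in $R$. By (i) we may assume $|R_1|\le2spn$. For a set $U$ of $s$ labels outside $R$, the expected number of edges joining $U$ to $R_1$ is at most $s^2/(2\lambda^2)$. By (\ref{eq:conc}), there are at least $s^2/(8\lambda)$ such edges with probability at most $e^{-s^2/(10\lambda)}=o(n^{-2s})$. So with probability $1-o(1)$, for every $R$, fewer than $s$ labels outside $R$ have more than $s/(4\lambda)$ neighbors in $R_1$.

Let $R_2$ consist of $R$ and all labels with at least two neighbors in $R$. By (i), $|R_2|\le\lambda^7$. Discard the labels in $R$, those with at least two neighbors in $R_2$, and those with more than $s/(4\lambda)$ neighbors in $R_1$. At most $\lambda^{15}$ labels are discarded. For any other label $r$, let $z$ be its neighbor in $R_2$, or any neighbor if there is none in $R_2$. Each other neighbor of $r$ has at most one neighbor in $R$. Hence $r$ is close to at most $s/(4\lambda)$ elements of $R\setminus\Gamma_c(z)$.

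Now let $T$ be spread. We may assume that it has more than $b$ entries. Sample $s$ entries independently and uniformly. With probability $1-O(1/\lambda)$ they are distinct labels. Suppose that $r$ is close to more than $b$ entries outside $\Gamma_c(z)$. Then more than $s/(4\lambda)$ samples are such entries, except with probability $e^{-s/(8\lambda)}=o(n^{-2})$. Choose a sample $R$ of distinct labels that works for all such pairs $r,z$, and let $\Ex_c(T)$ be the set discarded for $R$.

A label outside $\Ex_c(T)$ that is close to more than $2b$ entries lies in a set $\Gamma_c(z)$ containing more than $b$ entries. Two such sets share at most $a/\lambda^7$ entries, so by inclusion--exclusion there are at most $2\lambda$ of them. Finally, $\lambda^{15}+4\lambda pn\le\sqrt k$.

(iii) We may assume that $t$ is a positive integer. We first show that, for every set $R$ of $t\le a$ labels,
\begin{equation}\label{eq:hole}
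\text{at most $\lambda^2ke^{-pt}$ labels have no $\Gamma'_c$-neighbor in $R$.}
\end{equation}
The argument goes back to Erd\H os \cite{Erdos}. If (\ref{eq:hole}) fails, then by (ii) there is a set $U$ of $m=\lceil\lambda^2ke^{-pt}/2\rceil$ such labels, disjoint from $R$, each close to at most $2b$ elements of $R$. Call a pair in $U\times R$ \emph{open} if it has no common neighbor outside $U\cup R$. There are at least $m(t-2b)$ open pairs. None is an edge of $\Gamma_c$: by maximality its ends would have a common $\Gamma'_c$-neighbor, lying in $U\cup R$, and this would give a $\Gamma'_c$-edge between $U$ and $R$. Openness does not depend on the edges between $U$ and $R$. As $m\ge\lambda^2\sqrt k/2\ge a\lambda$, the probability that such $U,R$ exist is at most
$$\sum_{t\le a}n^t\Bigl(\frac{en}m\Bigr)^me^{-pm(t-2b)}\le\sum_{t\le a}e^{a\lambda}\Bigl(\frac{2e^2}{\lambda^2}\Bigr)^m=o(1).$$

Let $j=\lceil4\lambda/\ln\lambda\rceil$, and let $Q_0$ be the set of labels with at most $j$ $\Gamma'_c$-neighbors in $R$. Delete each element of $R$ independently with probability $\beta=1/\ln\lambda$, and apply (\ref{eq:hole}) to what remains. Taking expectations gives
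$$\beta^j|Q_0|\le\lambda^2ke^{-pt}\bigl(1+\beta(e^p-1)\bigr)^t\le\lambda^2k^{1+\beta}e^{-pt},$$
so $|Q_0|\le k^{1+\delta/2}e^{-pt}$.

Next fix $T$ and $\Gamma_{\bar c}$. For a label $r'$, let $T[r']$ consist of the entries whose $\bar c$-coordinates are $\bar c$-close to $r'$. Call a label $r$ \emph{bad} if it is not a $c$-coordinate in $T$ and, for some $r'$ with $|T[r']|\le4b$, it has at least $j$ neighbors among the $c$-coordinates of $T[r']$. Labels are bad independently, each with probability at most $n2^j/j!\le k^{-2}$. So at least $5a$ labels are bad with probability at most $k^{-5a}$. There are at most $k^{4a}$ lists, so we may assume that this happens for no $T$.

Take $R$ to be a set of $t$ distinct $c$-coordinates of $T$. Let $Q$ consist of $Q_0$, the bad labels, and all $c$-coordinates of $T$. Then $|Q|\le|Q_0|+7a\le k^{1+\delta}e^{-pt}$. If $\psi$ is as in (iii), every entry whose $c$-coordinate is $\Gamma'_c$-adjacent to $\psi_c$ belongs to $T[\psi_{\bar c}]$. Hence $\psi_c\in Q$.
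\end{proof}

Fix $F$ as in Lemma \ref{lem:F}. For $\ph=(\ph_1,\ph_2):V\to\Phi$, let $G_\ph$ be the spanning subgraph of $G$ formed by the edges that $\ph$ maps to edges of $F$. It is triangle-free. We call $\ph_c(v)$ the \emph{$c$-label} of $v$.

\begin{lem}\label{lem:main}
Let $0<\eps<1/10$ and let $k$ be large in terms of $\eps$. For some $\ph$, every independent set $I$ of $G_\ph$ has $w(I)<(1+3\eps)a$.
\end{lem}

\begin{proof}
Suppose not. Since $w\le1$, for each $\ph$ we can fix an independent set $I$ of $G_\ph$ with
$$(1+3\eps)a\le w(I)\le2a.$$
Let $\ph$ be uniformly random, and put
$$d=\lceil(1+\eps)a\rceil,\qquad g=\lfloor(\ln\lambda)^{1/6}\rfloor,\qquad q=k^{-1/4}.$$
Thus $g\to\infty$ and $\delta\le g^{-3}$. Implicit constants may depend on $\eps$, and ties are broken by fixed rules.

The sets $\{\psi:\psi_c\in\Gamma_c(z)\}$ are independent in $F$, and part of $I$ may be explained by them. We shall choose this part to be nearly as heavy as possible, and then find a heavier one.

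A \emph{guide} consists of random \emph{marks} $M_u$ ($u\in V$), jointly distributed with $\ph$, such that
$$\sum_uw_u\Ent(M_u)\le k^{1/3},$$
together with labels $z_1(v),z_2(v)$ for each $v\in V$ that are functions of the marks $(M_u:g^3w_u\ge w_v)$. It \emph{captures} $v$ if $v\in I$ and $\ph_c(v)\in\Gamma_c(z_c(v))$ for some $c$. Its \emph{value} is the expected weight of the captured vertices, which is at most $2a$. Choose a guide whose value is within $1$ of the supremum. Let $J$ be the captured set and let $A=I\setminus J$.

For $u\in V$, $t\in\{1/g,2/g,\dots,1\}$ and $f:V\to[0,1]$, define
$$\deg_{u,t}(f)=\min\Bigl\{dtw_u,\ \sum_{v\in N(u)}f_v\min(tw_u,w_v)\Bigr\}.$$
We identify sets with their indicator functions. Let $\Psi(S)=\sum_{u\in A}\sum_t\deg_{u,t}(S)\le2gda$, and let $J^*$ maximize $g^2d\,w(S)-\Psi(S)$ over $S\subseteq J$. Comparing $J^*$ with $J$ and with its own subsets gives
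\begin{equation}\label{eq:robust}
w(J^*)\ge w(J)-\frac{2a}g,\qquad\Psi(J^*)-\Psi(J^*\setminus Z)\le g^2d\,w(J\cap Z)\quad\text{for all }Z\subseteq V.
\end{equation}
The first claim replaces $J^*$ by a uniformly small function, in the spirit of the dense models of Green and Tao \cite{GT}.

\begin{clm}\label{clm:model}
There is a random function $\pi:V\to[0,d/k]$ with $\E\sum_vw_v\pi_v\ge\E w(J^*)-o(a)$ and
$$\E\sum_{u\in A}\max_t\bigl(\deg_{u,t}(\pi)-\deg_{u,t}(J^*)\bigr)^+=O(a^2/\lambda).$$
\end{clm}

\begin{proof}
Order $V$ by non-increasing $w$. Select each vertex of $J^*$ independently with probability $q$, and let $\xi_v$ indicate that $v$ is selected. Let $\mathcal G_v$ consist of the marks $(M_u:g^3w_u\ge w_v)$ and the values $\xi_u$ for $u$ before $v$. These form a filtration. Put $\rho_v=\Pr(v\in J^*\mid\mathcal G_v)$ and $\pi_v=\min(\rho_v,d/k)$.

Let $\nu'_v$ be the law of $\ph(v)$ given $\mathcal G_v$. If $v\in J^*$, then $\ph(v)$ lies in a set $U_v$, determined by $\mathcal G_v$, of density at most $(1+1/\lambda)a/k$ in $\Phi$. By (\ref{eq:gibbs}) with $\sigma=\eps1_{U_v}$,
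$$D(\nu'_v)\ge\eps\rho_v-(e^\eps-1)(1+1/\lambda)a/k\ge\eps(\rho_v-d/k).$$
So $\rho_v-\pi_v\le D(\nu'_v)/\eps$. For $\tau>0$, apply Lemma \ref{lem:info} to the vertices with $w_v>\tau$, letting $W$ consist of $(M_u:g^3w_u>\tau)$ and $(\xi_u:w_u>\tau)$. Integrate over $\tau$, and use subadditivity of entropy and (\ref{eq:ent}) with $\beta=1/k$. We obtain
$$\E\sum_vw_vD(\nu'_v)\le g^3k^{1/3}+2qa\lambda+1=o(a).$$
This proves the first assertion.

Fix $u$ and $t$. Let $\kappa_v=\min(1,w_v/(tw_u))$ for $v\in N(u)$, and $\kappa_v=0$ otherwise. We apply (\ref{eq:conc}) twice to $\sum\kappa_v\xi_v$, once with the filtration $\mathcal G_v$ and once conditionally on $J^*$. With probability at least $1-2k^{-2}$,
$$(1-1/\lambda)\,q\sum_v\kappa_v\rho_v-2\lambda^2\le\sum_v\kappa_v\xi_v\le(1+1/\lambda)\,q\,\kappa(J^*)+2\lambda^2.$$
In that case $\deg_{u,t}(\pi)\le\deg_{u,t}(J^*)+O(a/\lambda)w_u$. Since $w(A)\le2a$, and the failures contribute at most $2gk^{-2}dk$ in expectation, the second assertion follows.
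\end{proof}

We now reweight $I$. Let $y^*$ maximize
$$\sum_v\bigl(1_A(v)+\pi_v\bigr)y^*_v-d\,\alpha(y^*)\qquad\text{subject to }0\le y^*\le w.$$
By (\ref{eq:dual}), $\sum\pi_vy^*_v\le d\alpha(y^*)$, so $y^*(A)$ is at least this maximum. Comparing with $w$ gives $y^*(A)\ge w(A)+\sum w_v\pi_v-d$. By (\ref{eq:robust}) and Claim \ref{clm:model},
\begin{equation}\label{eq:gain}
\E y^*(A)\ge\E w(I)-d-o(a)\ge\eps a.
\end{equation}
For $u\in A$, let $y_u=t(u)w_u$, where $t(u)\in\{1/g,\dots,1\}$ is least such that $y_u\ge y^*_u$. Put $y=g^2w$ on $J$ and $y=0$ outside $I$. Thus $w/g\le y\le g^2w$ on $I$, and $y(I)\le2g^2a$.

Write $e(X)$ for the sum of $\min(y_u,y_v)$ over the edges $uv$ of $G$ inside $X$, and $e(X,Y)$ for the same sum over the edges between $X$ and $Y$. The next claim is the inequality one would have in a $d$-regular graph. The exchange step in its proof is a variant of one used by Zhu \cite{Zhu}.

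\begin{clm}\label{clm:degree}
For every random partition $I=X\cup Y\cup Z$ with $X\subseteq A$,
$$d\,\E[y(X)-y(Z)]\le\E[2e(X)+e(X,Y)]+O(a^2/g).$$
\end{clm}

\begin{proof}
Let $S$ be independent in $G$, and put $y'_v=(y^*_v-y^*(S\cap N[v]))^+$. If $S'$ is independent and $y'>0$ on $S'$, then $S'\cup(S\setminus N[S'])$ is independent and has $y^*$-weight at least $y'(S')+y^*(S)$. Hence $\alpha(y')\le\alpha(y^*)-y^*(S)$. The optimality of $y^*$ now gives
$$d\,y^*(S)\le\sum_v\bigl(1_A(v)+\pi_v\bigr)\min\bigl(y^*_v,\,y^*(S\cap N[v])\bigr).$$
Consequently the function
$$f_u=d\,y^*_u-\sum_{v\in N[u]}\bigl(1_{A\setminus Z}(v)+\pi_v\bigr)\min(y^*_u,y^*_v)$$
satisfies $\alpha(f)\le y(A\cap Z)$. A vertex $u\in X$ with $f_u>0$ has fewer than $d$ neighbors $v\in X$ with $y^*_v\ge y^*_u$. These vertices therefore induce a $d$-colorable graph, and $\sum_{u\in X}f_u^+\le d\,y(A\cap Z)$.

For $u\in X$ we have
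$$d\,y^*_u\le f_u^++2y_u+\sum_{v\in N(u)\cap(A\setminus Z)}\min(y_u,y_v)+\deg_{u,t(u)}(\pi).$$
This is trivial if the last term equals $dy_u$, and otherwise it follows from the definition of $f_u$. Sum over $u\in X$ and take expectations. Replacing $y^*_u$ by $y_u$ on the left, replacing $\pi$ by $J^*$ using Claim \ref{clm:model}, and dropping the terms $2y_u$ together cost $O(a^2/g)$. Finally, by (\ref{eq:robust}),
$$\sum_{u\in X}\deg_{u,t(u)}(J^*)\le\sum_{u\in X}\deg_{u,t(u)}(J^*\setminus Z)+g^2d\,w(J\cap Z)\le e(X,J\setminus Z)+d\,y(J\cap Z).$$
Adding these estimates proves the claim.
\end{proof}

From now on $I$ is ordered by non-increasing $y$. The \emph{history} of its $i$th vertex $v$ consists of the first $i$ vertices and their $y$-values, the values of $\ph$ on the first $i-1$ vertices, and the marks $(M_u:g^5w_u\ge y_v)$. It determines all earlier histories. Since $y_v\le g^2w_v$, it also determines $z_1(v)$ and $z_2(v)$. Let $\nu_v$ be the law of $\ph(v)$ given the history, with marginals $\nu_v^1,\nu_v^2$.

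For $\tau>0$, apply Lemma \ref{lem:info} to the vertices with $y_v>\tau$, letting $W$ consist of all values $y_u1_{y_u>\tau}$ and the marks $(M_u:g^5w_u>\tau)$. The variable $y_u1_{y_u>\tau}$ has at most $g+1$ nonzero values, and it vanishes unless $g^2w_u>\tau$. Using (\ref{eq:ent}) with $\beta=k^{-1/2}$ and integrating over $\tau$, we get
\begin{equation}\label{eq:budget}
\E\sum_{v\in I}y_vD(\nu_v)\le\Bigl(\frac\lambda2+\ln(g+1)\Bigr)\E y(I)+g^2\sqrt k+g^5k^{1/3}\le\frac\lambda2\,\E y(I)+O(\lambda a/g).
\end{equation}

To bound the left-hand side from below, we classify vertices by how predictable their labels are. Let
$$B_c(v)=\Gamma_c(z_c(v))\cup\{r:\nu_v^c(r)\ge k^{-1/2-2\delta}\},\qquad C_c(v)=\{r:\nu_v^c(r)\ge k^{-2\delta}\}.$$
Then $|B_c(v)|\le2k^{1/2+2\delta}$ and $|C_c(v)|\le k^{2\delta}$. A vertex $v\in I$ has \emph{type $0$} if $\ph_c(v)\notin B_c(v)$ for both $c$. It has \emph{type $c$} if $\ph_c(v)\in B_c(v)\setminus C_c(v)$ and $\ph_{\bar c}(v)\notin B_{\bar c}(v)$. Otherwise it has no type. Vertices of type $0$ lie in $A$. A vertex is \emph{typical} if it has a type whose conditional probability, given its history, is at least $1/\lambda$.

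For $i=0,1,2$, let $T_i(v)$ list the first $a$ typical type $i$ neighbors of $v$ that precede $v$ (all of them if there are fewer). Let $\ell_i=\ell_i(v)$ be its length. These lists are determined by the history of $v$. Call $v$ \emph{regular} if the following hold for $c=1,2$.
\begin{enumerate}
\item[(R1)] The $c$-labels of $T_0(v)\cup T_{\bar c}(v)$ take at least $\ell_0+\ell_{\bar c}-b$ values.
\item[(R2)] The $c$-labels of $T_0(v)$ form a spread list, and so do those of $T_c(v)$.
\item[(R3)] No set $\Gamma_c(z)$ contains the $c$-labels of more than $b$ vertices of $T_0(v)$.
\end{enumerate}

\begin{clm}\label{clm:regular}
A fixed vertex $v\in V$ is an irregular vertex of $I$ with probability $O(k^{-3})$.
\end{clm}

\begin{proof}
The three conditions pass to sublists. So we may form the lists from the first $a$ typical neighbors of each type, whether or not they precede $v$, and whether or not $v\in I$. For each vertex $u$ of $I$ in turn, reveal its history, then its type, then $\ph(u)$. Whether $u$ joins a list is known before the last step. If $u$ is typical, each value of $\ph_c(u)$ then has conditional probability at most $\lambda k^{-1/2-2\delta}$ for types $0$ and $\bar c$, and at most $\lambda k^{-2\delta}$ for type $c$.

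Thus each of the following has conditional probability at most $\lambda^{-10}$: repeating an earlier label in (R1), taking a fixed label in (R2), and falling in a fixed $\Gamma_c(z)$ in (R3). Each involves at most $2a$ trials. By (\ref{eq:conc}), each occurs at most $a/\lambda^8$ times, except with probability $k^{-4}$. There are $O(n)$ counts to control.
\end{proof}

For regular $v$, let $E_c(v)$ be the union of the sets $\Ex_c$ of the two spread lists in (R2). Let $L_c(v)$ be the set of labels that are $c$-close to more than $2b$ entries of one of these lists. Then $|E_c(v)|\le2\lambda^{15}$ and $|L_c(v)|\le2\sqrt k$. By Lemma \ref{lem:F}(ii) and (R3),
\begin{equation}\label{eq:fewclose}
\text{a label outside $E_c(v)$ is $c$-close to the $c$-labels of at most $2b$ vertices of $T_0(v)$.}
\end{equation}
If $v$ has type $c$, let $m_v$ count the vertices of $T_c(v)$ whose $c$-labels are not $c$-close to $\ph_c(v)$. Partition $I$ as follows.
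\begin{itemize}
\item $X$ consists of the regular typical vertices of type $0$ with $\ph_c(v)\notin L_c(v)$ and $\ell_0+\ell_c<a$ for both $c$.
\item $Y_c$ consists of the regular typical vertices of type $c$ with $\ph_c(v)\notin E_c(v)$ and $\ell_0+m_v<a$. Put $Y=Y_1\cup Y_2$.
\item $Z$ consists of the other regular typical vertices of types $1$ and $2$, and the regular vertices with no type.
\item $Z'$ consists of all remaining vertices.
\end{itemize}

\begin{clm}\label{clm:cost}
We have $\E y(Z')=O(a/g)$ and
$$\frac1a\,\E\Bigl[2e(X)+e(X,Y)+\sum_{v\in Y}y_vm_v\Bigr]\le\E[y(X)-y(Z)]+O(a/g).$$
\end{clm}

\begin{proof}
Condition on the history of a regular vertex $v$. As $I$ is independent in $G_\ph$, the pair $\ph(v)$ is not adjacent in $F$ to $\ph(u)$ for any $u$ on the lists $T_i(v)$. Apply Lemma \ref{lem:F}(iii) to $T_0(v)\cup T_{\bar c}(v)$ and use (R1). This gives sets $Q_c$, determined by the history, such that
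\begin{equation}\label{eq:Q}
|Q_c|\le2k^{1+\delta}e^{-p\min(a,\,\ell_0+\ell_{\bar c})},\qquad\text{and}\quad\ph_{\bar c}(v)\notin L_{\bar c}(v)\ \Rightarrow\ \ph_c(v)\in Q_c.
\end{equation}
Suppose that $v$ is typical of type $0$ but is not in $X$. Then for some $c$, the label $\ph_c(v)\notin B_c(v)$ lies in $L_c(v)$, or it lies in $Q_c$ and $|Q_c|\le2k^{1/2+\delta}$. This has probability $O(k^{-\delta})$. The probability that $v$ has a type but is not typical is at most $3/\lambda$. With Claim \ref{clm:regular}, we get $\E y(Z')=O(g^2a/\lambda)=O(a/g)$.

Define a score, which is a function of the history and of $\ph(v)$:
$$\sigma_v=\begin{cases}p(2\ell_0+\ell_1+\ell_2),&v\in X,\\ \lambda/2+p(\ell_0+m_v),&v\in Y,\\ \lambda,&v\in Z,\\ 0,&v\in Z'.\end{cases}$$
For a fixed history, we bound the sum of $e^{\sigma_v}$ over the possible values of $\ph(v)$. Values with $v\in Z'$ contribute at most $n^2$. Those with $v\in X$ lie in $Q_1\times Q_2$, and contribute at most $4k^{2+2\delta}$ by (\ref{eq:Q}).

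Next consider values for which $v$ is regular and typical of type $c$, with $r=\ph_c(v)\notin E_c(v)$. Here $\sigma_v=\lambda/2+p\min(a,\ell_0+m_v)$. Fix $r\in B_c(v)$, which fixes $m_v$. Take the vertices of $T_0(v)\cup T_c(v)$ whose $c$-labels are not $c$-close to $r$. By (\ref{eq:fewclose}) and (R1), their $\bar c$-labels take at least $\ell_0+m_v-3b$ values. By Lemma \ref{lem:F}(iii), there are at most $5k^{1+\delta}e^{-p\min(a,\ell_0+m_v)}$ choices for $\ph_{\bar c}(v)$. Summing over $r$ and $c$, these values contribute $O(k^{2+3\delta})$.

Every other value with $v\in Z$ lies in $B_1(v)\times B_2(v)$, or has its $c$-coordinate in $C_c(v)\cup E_c(v)$ for some $c$. There are $O(k^{1+4\delta})$ such values, and they contribute $O(k^{2+4\delta})$.

The whole sum is thus at most $n^2k^{5\delta}$. By (\ref{eq:gibbs}), $D(\nu_v)\ge\E[\sigma_v\mid\text{history}]-5\delta\lambda$. Since $\delta y(I)\le2a/g$, inequality (\ref{eq:budget}) yields
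$$\frac2\lambda\,\E\sum_{v\in I}y_v\sigma_v\le\E y(I)+O(a/g).$$
For $v\in X\cup Y$ we have $\ell_0<a$, so $T_0(v)$ contains all earlier neighbors of $v$ in $X$. Similarly, for $v\in X$, the list $T_c(v)$ contains all earlier neighbors in $Y_c$. The quantity $\min(y_u,y_v)$ is the $y$-value of the later end of the edge $uv$, and $2p/\lambda=1/a$. Hence
$$\frac2\lambda\sum_{v\in I}y_v\sigma_v\ge\frac1a\Bigl(2e(X)+e(X,Y)+\sum_{v\in Y}y_vm_v\Bigr)+y(Y)+2y(Z).$$
The claim follows on writing $y(I)=y(X)+y(Y)+y(Z)+y(Z')$.
\end{proof}

Apply Claim \ref{clm:degree} to the partition $X,Y,Z\cup Z'$, and compare it with Claim \ref{clm:cost}. Since $d\ge(1+\eps)a$, we obtain
\begin{equation}\label{eq:sparse}
\E\Bigl[e(X)+\sum_{v\in Y}y_vm_v\Bigr]=O(a^2/g).
\end{equation}
Let $t_0=\lceil a/\sqrt g\,\rceil$. As $y\le w$ on $X$, (\ref{eq:greedy}) gives $y(X)\le t_0+e(X)/t_0$. So $\E y(X)=O(a/\sqrt g)$, and Claim \ref{clm:cost} gives the same bound for $\E y(Z)$.

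Let $Y^*$ consist of the vertices $v\in Y_c$ ($c=1,2$) with $\ell_c\ge t_0$ and $m_v\le t_0/10$. The vertices of $Y_c$ with $\ell_c<t_0$ have $w$-weight at most $t_0$ by (\ref{eq:greedy}). Those with $m_v>t_0/10$ have expected $y$-weight $O(a/\sqrt g)$ by (\ref{eq:sparse}). Hence the expected sum of $\min(y_v,w_v)$ over $I\setminus Y^*$ is $o(a)$. The sum over all of $I$ is at least $w(J)+y^*(A)$. By (\ref{eq:gain}),
\begin{equation}\label{eq:more}
\E w(Y^*)\ge\E w(J)+\eps a-o(a).
\end{equation}

\begin{clm}\label{clm:guide}
There is a guide of value at least $(1-o(1))\E w(Y^*)$.
\end{clm}

\begin{proof}
Using fresh randomness, select each typical vertex of type $1$ or $2$ independently with probability $q$. The new mark of a selected vertex $u$ records its type, $y_u/w_u$ and $\ph(u)$. All other marks are blank. There are at most $k^2$ possible marks. By (\ref{eq:ent}) with $\beta=1/k$, the weighted sum of their entropies is at most $6\lambda qa+1\le k^{1/3}$.

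Let $h=\lfloor0.9qt_0\rfloor$. For $v\in V$, take the first $h$ selected type $c$ neighbors $u$ of $v$ with $g^3w_u\ge w_v$ (all of them if there are fewer). Their order can be read from their marks. Let $\hat z_c(v)$ be a label $z$ for which $\Gamma_c(z)$ contains the $c$-labels of as many of them as possible. This defines a guide.

Condition on everything except the new selection, and let $v\in Y^*\cap Y_c$. Let $T$ consist of the first $t_0$ vertices of $T_c(v)$. Each $u\in T$ has $g^2w_u\ge y_u\ge y_v\ge w_v/g$, so it is eligible. Since $\ph_c(v)\notin E_c(v)$, there is $z\in\Gamma_c(\ph_c(v))$ such that at most $m_v+b\le t_0/5$ vertices of $T$ have $c$-labels outside $\Gamma_c(z)$. By Lemma \ref{lem:F}(i) and (R2), any other set $\Gamma_c(z')$ contains the $c$-labels of at most $t_0/5+a/\lambda^7\le t_0/4$ vertices of $T$.

By (\ref{eq:conc}) and a union bound over $z'$, the following holds with probability $1-o(1)$. At least $h$ vertices of $T$ are selected, at most $0.3qt_0$ of these have $c$-labels outside $\Gamma_c(z)$, and at most $0.3qt_0$ have $c$-labels in any one $\Gamma_c(z')$ with $z'\ne z$. Then $\hat z_c(v)=z$, and $v$ is captured.
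\end{proof}

By (\ref{eq:more}), the guide of Claim \ref{clm:guide} has value greater than $\E w(J)+1$. This contradicts our choice of guide and proves Lemma \ref{lem:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $k/\ln k$ is increasing for large $k$, we may assume that $\chi_f(G)=k$. Take $\ph$ from Lemma \ref{lem:main}. The subgraph $H=G_\ph$ is triangle-free, and the weights $w$ show that
$$\chi_f(H)\ge\frac k{(1+3\eps)a}=\frac{1-o(1)}{1+3\eps}\sqrt{\frac k{\ln k}}.$$
As $\eps$ is arbitrary, the first assertion follows. Inverting it gives the upper bound on $k(x)$. The lower bound is Theorem \ref{thm:MS} applied to subgraphs of complete graphs.
\end{proof}

\section{Projective spaces and larger cliques}\label{sect:cliques}

We keep $k=\chi_f(G)$, $\lambda$, $w$, the facts (\ref{eq:greedy})--(\ref{eq:conc}) and Lemma \ref{lem:info}. All other notation is new, and implicit constants may depend on $s$. Let $t=s-1$, choose a prime $q$ with $k\lambda^5\le q^t\le2^tk\lambda^5$, and put $a=q\lambda^5$.

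A \emph{point} is a one-dimensional subspace of $\mathbb F_q^{t+1}$, and $\perp$ refers to the standard bilinear form. The orthogonality graph on points, with loops, is regular with density $\varrho\in[1/(2q),1/q]$, and its nontrivial eigenvalues have absolute value $q^{(t-1)/2}$; see \cite{AK} or \cite[Section 2.1]{Bradac}. By the expander mixing lemma, for sets of points $X,Y$,
\begin{equation}\label{eq:mix}
\bigl|\,\#\{(x,y)\in X\times Y:x\perp y\}-\varrho|X||Y|\,\bigr|\le q^{(t-1)/2}\sqrt{|X||Y|}.
\end{equation}

Let $\Phi$ be the set of pairs of points $(x,y)$ with $x\perp y$, so $q^{2t-1}\le|\Phi|\le4q^{2t-1}$. Order $V$ by non-increasing $w$. For $\ph:V\to\Phi$, write $\ph(v)=(x_v,y_v)$. Form $G_\ph$ by keeping an edge $uv$ of $G$, with $u$ before $v$, if $x_u\perp y_v$ and $x_v\not\perp y_u$. This is the rule of Brada\v c \cite{Bradac}.

The graph $G_\ph$ is $K_s$-free. Indeed, in a clique with pairs $(x_1,y_1),\dots,(x_s,y_s)$ in order, $y_j$ is orthogonal to $x_1,\dots,x_j$ but not to $x_{j+1}$. So $x_1,\dots,x_s$ span $\mathbb F_q^s$, although $y_s$ is orthogonal to all of them.

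The dimension argument in the proof below is adapted from \cite{Bradac}. Lemma \ref{lem:info} allows us to run it in an arbitrary graph.

\begin{proof}[Proof of Theorem \ref{thm:cliques}]
Since $k/a\ge k^{1-1/t}/\lambda^8$, it suffices to find $\ph$ for which all independent sets of $G_\ph$ have weight less than $a$. Suppose instead that each $G_\ph$ has an independent set $I$ with $a\le w(I)\le2a$, and let $\ph$ be uniformly random. The \emph{history} of the $i$th vertex $v$ of $I$ consists of the first $i$ vertices of $I$ and the values of $\ph$ on the first $i-1$. Let $\nu_v$ be the law of $\ph(v)$ given this history.

Apply Lemma \ref{lem:info} with $W=\{v\in I:w_v>\tau\}$, use (\ref{eq:ent}) with $\beta=a/k$, and integrate over $\tau$. This gives $\E\sum_{v\in I}w_vD(\nu_v)\le(\ln(k/a)+1)\E w(I)$. Put $h=\ln(q^t\lambda^{10})\le\ln(|\Phi|a/k)$. Then
$$\E\sum_{v\in I}w_v\Ent(\nu_v)\ge(h-1)\E w(I).$$
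Call $v\in I$ \emph{diffuse} if $|\Phi|^{-2}\le\nu_v(\ph(v))\le e^{2-h}$. We have
$$\Ent(\nu_v)\le h-2+2\ln|\Phi|\cdot\Pr(v\text{ is diffuse}\mid\text{history})+o(1),$$
so the diffuse vertices have expected weight $\Omega(a/\lambda)$.

A diffuse vertex has \emph{type} $(A,B)$, where $A$ and $B$ are integer powers of $e$, if the marginal probabilities of $x_v$ and $y_v$ under $\nu_v$ lie in $(1/(eA),1/A]$ and $(1/(eB),1/B]$ respectively. There are $O(\lambda^2)$ types. Fix a type $(A,B)$ whose vertices have expected weight at least $4\kappa a/\lambda^3$, where $\kappa>0$ is a constant. Call $v$ \emph{good} if it has this type, and this event has probability at least $\kappa/\lambda^3$ given its history. The good vertices have expected weight at least $2\kappa a/\lambda^3=2\kappa q\lambda^2$.

Condition on a history and on $v$ being good. Then $x_v$ and $y_v$ have at most $eA$ and $eB$ possible values. Each value of $x_v$, of $y_v$ and of $(x_v,y_v)$ has probability at most, respectively,
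\begin{equation}\label{eq:atoms}
O(\lambda^3/A),\qquad O(\lambda^3/B),\qquad O(\lambda^{-7}q^{-t}).
\end{equation}
Thus $\Omega(\lambda^7q^t)$ orthogonal pairs are possible, and (\ref{eq:mix}) implies $AB=\Omega(\lambda^7q^{t+1})$. Put $B_0=B\lambda^{-7/2}$.

Fix $v\in V$ and reveal the vertices of $I$ in order. At any time and for any point $y$, let $S(y)$ be the span of the points $y_u$, taken over the good neighbors $u$ of $v$ revealed so far that satisfy $x_u\perp y$. Let
$$Z=\{y:q^{\dim S(y)}\le B_0\}.$$
This set can only shrink.

We first show that $v$ cannot be good if $|Z|\le B_0$ when it is reached. Otherwise, condition on its history and on its being good. By (\ref{eq:atoms}), $y_v\in Z$ with probability $o(1)$. Since $I$ is independent, $x_v\perp S(y_v)$. For $y\notin Z$, at most $2q^t/B_0$ points are orthogonal to $S(y)$. So only $O(q^t\lambda^{7/2})$ pairs with $y_v\notin Z$ are possible, and these also have total probability $o(1)$. This is absurd.

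Next let $\Xi=\sum_{y\in Z}(t+2-\dim S(y))$, which never increases and satisfies $|Z|\le\Xi\le(t+2)|Z|$. Suppose that $|Z|>B_0$, and condition on the history of the next vertex $u$ and on its being a good neighbor of $v$. Choose $Z_0\subseteq Z$ with $|Z_0|\ge|Z|/(t+2)$ on which $\dim S(y)$ takes a single value $l$.

By (\ref{eq:mix}), at most $16q^{t+1}/|Z_0|=O(A\lambda^{-7/2})$ points are orthogonal to fewer than $|Z_0|/(4q)$ points of $Z_0$. By double counting, at most $16q^l\le16B_0$ points lie in $S(y)$ for at least $|Z_0|/(8q)$ points $y\in Z_0$. By (\ref{eq:atoms}), with probability at least $1/2$, the point $x_u$ avoids the first of these sets and $y_u$ avoids the second. In that case $\dim S(y)$ increases for at least $|Z_0|/(8q)$ points of $Z_0$, so $\Xi$ is multiplied by at most $1-1/(8q(t+2)^2)$.

Initially $\Xi=O(q^t)$. By (\ref{eq:conc}), there is an integer $m=O(q\lambda)$ such that, with probability at least $1-k^{-2}$, either $v$ has fewer than $m$ good neighbors or $|Z|\le B_0$ after the first $m$ of them. So the good vertices with at least $m$ earlier good neighbors have expected weight at most $1/k$. By (\ref{eq:greedy}), the other good vertices have weight at most $m$. This contradicts the lower bound $2\kappa q\lambda^2$.
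\end{proof}

\end{document}
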